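\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\def\Pro{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\O{\mathcal{O}}
\def\X{\mathsf{X}}

\begin{document}

\title{Phase coexistence for the stochastic reaction-diffusion equation with super-linear multiplicative noise and strong dissipativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a phase transition for the non-gradient equation
$\partial_t u=\Delta u+f(u)+\e^2h+\e\sigma(u)\dot W$ on $\R^d$, $d\ge2$, where $f$ is bistable and strongly dissipative and $\sigma$ may grow super-linearly. We compute two numbers $h_-\le h_+$. For $h_-<h<h_+$ and small $\e$ there are two distinct invariant measures, even when $\sigma$ is bounded below. In that case, only one of the two phases survives for $h$ outside $[h_-,h_+]$. Under an explicit condition on $f$ and $\sigma$, we have $h_-<h_+$ for a generic noise covariance. The phases then coexist on an open set of parameters, in contrast with the Gibbs phase rule.
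\end{abstract}

\section{Introduction}

We study the long-time behavior of the stochastic reaction-diffusion equation (SRDE)
\begin{equation}\label{eq:SRDE}
\frac{\partial u}{\partial t}(t,x)=\Delta u(t,x)+f(u(t,x))+\e^2h+\e\sigma(u(t,x))\dot W(t,x),\qquad x\in\R^d,\ d\ge2 .
\end{equation}
The force $f$ comes from a potential with two wells of equal depth at $\pm1$, and the constant $h$ is an external field. The Gaussian noise $\dot W$ is white in time. In space it is smooth and stationary, with a finite range of dependence.

Super-linear noise can make solutions explode \cite{mueller}; see \cite{salins-crit,salins-zhang} for recent work on the critical growth rate. Salins \cite{salins} showed on bounded domains that a force of size $|u|^\beta$ pointing toward the origin prevents explosion for noise of size $|u|^\gamma$. For trace-class noise his condition is $\gamma<(\beta+1)/2$. His proof rests on the fact that such a force makes the solution forget how large it was initially. We ask the next question: does the solution forget its initial condition altogether?

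On the whole space, invariant measures were constructed in \cite{assing,ashkarian}, and ergodicity on the line is studied in \cite{shang}. The authors of \cite{ashkarian} describe the ergodic theory on unbounded domains as largely open. The examples with several invariant measures that we know of rely on special structure. This may be an absorbing state \cite{kkms}, the absence of a drift, or reversibility with respect to a Gibbs measure that has a phase transition \cite{gjs,cgw}. Equation \eqref{eq:SRDE} with $\inf\sigma>0$ has in general none of these. To our knowledge, no phase transition has been proved for such an equation.

Theorem \ref{thm:main} provides one and locates it. We define an explicit even function $H$ on the unit sphere and put $h_-=\min H$, $h_+=\max H$. For small noise,
\[
\text{a phase near $+1$ and a phase near $-1$ coexist if } h_-<h<h_+,
\]
and one of them disappears if $h\notin[h_-,h_+]$. For the Allen--Cahn force $f(u)=u-u^3$, and any admissible $\sigma$ equal to $2+u$ on $[-1,1]$, we have $h_-<h_+$ for an open dense set of noises. The same holds for additive noise with suitable asymmetric $f$.

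The reason is geometric. Without noise and field, a flat front between $-1$ and $+1$ is at rest. With them, a front with normal $e$ moves at a speed proportional to $\e^2(h-H(e))$. If $h_-<h<h_+$, the plus phase advances along one axis, in both senses, and the minus phase advances along another. A droplet of either phase is therefore squeezed between two parallel fronts and disappears in linear time.

That linear erosion of droplets implies stability under noise is Toom's theorem for cellular automata \cite{toom}. Its consequence, coexistence on open sets of parameters, was emphasized by Bennett and Grinstein \cite{bg}. Physicists have observed it in other anisotropic models \cite{hjg,lge}. Here the deterministic equation is isotropic and scalar, and the anisotropy comes from the noise alone. Noise-induced corrections to front speeds were studied in \cite{brassesco,hamster,bosch}.

The proof has three ingredients. The first is a local version of Salins's argument, which bounds the solution in a box whatever happens outside it. Bounds of this type for bounded $\sigma$ are due to Moinat and Weber \cite{mw}. The second is a random approximate front with error $o(\e^2)$. A free front roughens in time, so we tie it to a moving plane by a restoring force that is itself $o(\e^2)$. The third is a Fife--McLeod subsolution \cite{fm} built on this front, which reduces the problem to Toom's theorem by a block argument.

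Section \ref{S:assum} contains the assumptions and the main result. Section \ref{S:estimates} gives the uniform bounds and the approximate front, and Section \ref{S:proof} proves the theorem. Section \ref{S:comparison} shows that $h_-<h_+$ generically and says what remains open. The appendix contains the moment bounds.

\section{Notation, assumptions and main result}\label{S:assum}

\subsection{Notation}
The heat kernel of $\Delta$ is $p_t$, and $\|\cdot\|_m$ is the norm of $L^m(\Omega)$. Constants do not depend on $\e$. For a random field $X$ we write $X=\O(A)$ if $\|X(t,x)\|_m\le C_mA$ for every $m$, uniformly in $(t,x)$. An event has \emph{overwhelming probability} if its complement has probability $O(\e^K)$ for every $K$. The state space is $\X=L^2(\R^d,\rho\,dx)$, where $\rho(x)=\exp(-\sqrt{1+|x|^2})$.

\subsection{Assumptions}

\begin{assumption}\label{A:growth}
The functions $f$ and $\sigma$ are smooth. For some $K_0>0$, $\beta>1$ and $1\le\gamma<\frac{\beta+1}2$,
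\[
|f(u)|\le K_0(1+|u|^\beta),\qquad f'(u)\le K_0-K_0^{-1}|u|^{\beta-1},\qquad |\sigma'(u)|\le K_0(1+|u|)^{\gamma-1}.
\]
\end{assumption}

\begin{assumption}\label{A:wells}
We have $f(\pm1)=0$, $f'(\pm1)<0$, and $uf(u)<0$ for $|u|>1$. The potential $P(u)=-\int_{-1}^uf$ is positive on $(-1,1)$, and $P(1)=0$.
\end{assumption}

\begin{assumption}\label{A:noise}
$W(t,x)=\int_0^t\int q(x-x')\,\xi(ds,dx')$, where $\xi$ is a space-time white noise and $q\in C_c^\infty(\R^d)$ is real and not identically zero.
\end{assumption}

Assumption \ref{A:growth} implies that, for every $A>0$,
\begin{equation}\label{eq:monotone}
2(f(u)-f(v))(u-v)+A(\sigma(u)-\sigma(v))^2\le C_A(u-v)^2 .
\end{equation}
The variational theory \cite{kr,pardoux} then gives the following standard facts. For each $u_0\in\X$ there is a unique global solution of \eqref{eq:SRDE}. It has values in $H^1_{\rm loc}$ for almost every time, and it depends continuously on $u_0$ in mean square. So it is a Feller process on $\X$.

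If $u_0$ is bounded and continuous, It\^o's formula bounds $\E\int|u(t)|^m\rho\,dx$ for every $m$, and the mild formulation shows that $u$ is jointly continuous. It\^o's formula also bounds $t^{-1}\int_0^t\E\int(u^2+|\nabla u|^2)\rho^{1/2}dx\,ds$ for $t\ge1$. Hence the time averages of the law of $u$ are tight in $\X$, and their limit points are invariant measures.

Let $U$ be the standing front, defined by $U'=\sqrt{2P(U)}$ and $U(0)=0$. Then $U''+f(U)=0$, $U(\pm\infty)=\pm1$, and all derivatives of $U$ decay exponentially. Put
\[
L=\partial_z^2+f'(U),\qquad I=\int (U')^2dz,\qquad \Pi g=\frac1I\int gU'\,dz,\qquad Qg=g-U'\,\Pi g .
\]
Then $LU'=0$, and $L$ has a spectral gap \cite[Section 5.4]{henry}: there is $\nu\in(0,1]$ such that
\begin{equation}\label{eq:gap}
\|e^{tL}Q\|_{C^k_b(\R)\to C^k_b(\R)}\le C_ke^{-\nu t},\qquad k\ge0 .
\end{equation}
We also write $\chi=f''(U)U'$. An integration by parts gives
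\begin{equation}\label{eq:cancel}
\int\chi\,(U')^2dz=2\int f'(U)f(U)U'\,dz=0 .
\end{equation}

\subsection{Main result}
For $\theta\in\R$ and $w\ge0$ define
\[
J(t,\theta)=\int\chi(z)\,\big|e^{tL}\big(\sigma(U)e^{i\theta\,\cdot}\big)(z)\big|^2dz,\qquad
\Gamma(\theta,w)=-\frac14\int_0^\infty e^{-2wt}J(t,\theta)\,dt .
\]
By \eqref{eq:gap} and \eqref{eq:cancel}, $|J(t,\theta)|\le Ce^{-\nu t}$. So $\Gamma$ is bounded and continuous, and it is even in $\theta$. For a unit vector $e$ let
\begin{equation}\label{eq:H}
H(e)=\frac1{(2\pi)^d}\int_{\R^d}\Gamma\big(k\cdot e,\,|k|^2-(k\cdot e)^2\big)\,|\hat q(k)|^2dk,\qquad h_-=\min H,\quad h_+=\max H .
\end{equation}
Note that $H(-e)=H(e)$. Fix $\delta\in(0,\frac12)$ and consider the disjoint closed sets
\[
E_\pm=\{\varphi\in\X:\ |\varphi\mp1|\le\delta\text{ a.e. on the unit ball}\}.
\]

\begin{theorem}\label{thm:main}
Under Assumptions \ref{A:growth}--\ref{A:noise}, the following hold for all sufficiently small $\e>0$.
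\begin{enumerate}
\item[(i)] If $h>h_-$, the solution with $u_0\equiv1$ satisfies $\Pro(u(t)\in E_+)\ge1-\delta$ for all $t\ge0$. There is an invariant measure $\pi_+$, invariant also under translations, with $\pi_+(E_+)\ge1-\delta$. If $h<h_+$, the same holds with $-1$, $E_-$ and $\pi_-$.
\item[(ii)] Suppose that $\inf\sigma>0$. If $h>h_+$, every invariant measure $\pi$ satisfies $\pi(E_+)\ge1-\delta$. If $h<h_-$, every invariant measure satisfies $\pi(E_-)\ge1-\delta$.
\end{enumerate}
The smallness required of $\e$ is uniform for $h$ in compact subsets of these half-lines. In particular, \eqref{eq:SRDE} has at least two invariant measures when $h_-<h<h_+$.
\end{theorem}

\begin{proposition}\label{prop:generic}
Let $\psi=\sigma(U)$. Suppose that either
\begin{equation}\label{eq:criterion}
\int\chi\,\big((\psi')^2-\psi\psi''\big)\,dz\ne0,\qquad\text{or}\qquad \sigma\equiv1\ \text{ and }\ \int\chi^3dz\ne0 .
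\end{equation}
Then $h_-<h_+$ for all $q$ in a subset of $C_c^\infty(\R^d)$ that is open and dense for the $L^2$ norm.
\end{proposition}

The substitution $u\mapsto-u$ preserves the assumptions and replaces $h,H$ by $-h,-H$. It therefore suffices to prove the statements about the plus phase.

\section{Estimates}\label{S:estimates}

\subsection{Suprema and comparison}
Let $\eta\in(0,1)$ be a small parameter, equal to $\e$ unless we say otherwise. We call a random field $X$ \emph{regular} if there is $C_0$ such that, for every $m$,
\[
\|X(w)-X(w')\|_m\le C_m\eta^{-C_0}|w-w'|^{1/4}\qquad\text{for space-time points with }|w-w'|\le1 .
\]

\begin{lemma}\label{lem:sup}
Let $X$ be regular on a box of diameter at most $\eta^{-C_0}$, and suppose that $X=\O(\eta^a)$ with $a>0$. Then $\Pro(\sup|X|>\eta^{a'})\le C_K\eta^K$ for all $a'<a$ and all $K$.
\end{lemma}

\begin{proof}
Cover the box by polynomially many cubes of side $\eta^{4(C_0+a)}$. By Kolmogorov's criterion, the supremum of $|X|$ over each cube is $\O(\eta^a)$. Apply Chebyshev's inequality with large $m$.
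\end{proof}

We write $G\,d\xi$ for the noise term $\int G(t,x;x')\,\xi(dt,dx')$, and we measure $G(t,x)$ in $L^2(dx')$. Suppose that $dZ=(\Delta Z-\kappa Z)dt+G\,d\xi$ and $Z(0)=0$, with $\kappa\ge1$. The Burkholder--Davis--Gundy (BDG) and Minkowski inequalities give
\begin{equation}\label{eq:BDG}
\|Z(t,x)\|_m^2\le C_m\int_0^te^{-2\kappa(t-t')}\Big(\int p_{t-t'}(x-x')\|G(t',x')\|_m\,dx'\Big)^2dt' .
\end{equation}
The same estimate for increments shows that $Z$ is regular if $\kappa$ and the moments of $G$ are bounded by a power of $1/\eta$.

Next let $O$ be a bounded open box. Let $u,v$ be continuous adapted fields on $[t_0,T]\times O$, belonging to $L^2(t_0,T;H^1_{\rm loc})$, such that
\begin{align}
du&=(\Delta u+f(u)+a)\,dt+\e\sigma(u)\,dW,\label{eq:u-a}\\
dv&=(\Delta v+b)\,dt+\e g\,dW .\nonumber
\end{align}
Here $a,b,g$ are progressively measurable and locally bounded.

\begin{lemma}\label{lem:comparison}
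Almost surely, the following holds for every $t\le T$. Suppose that $v(t_0)\le u(t_0)$. Suppose that the set $\{v>u\}\cap([t_0,t]\times O)$ stays at a positive distance from $\partial O$, and that $b\le f(v)+a$ and $g=\sigma(v)$ on this set. Then $v\le u$ on $[t_0,t]\times O$.
\end{lemma}

\begin{proof}
Fix a compact set $K\subset O$. Let $\tau$ be the first time at which a hypothesis fails or $\{v>u\}$ leaves $K$. Before $\tau$, It\^o's formula \cite{pardoux} and \eqref{eq:monotone} show that $Y=\int((v-u)^+)^2dx$ satisfies $dY\le CY\,dt+dM$ for a local martingale $M$. Since $Y(t_0)=0$, localization and Gr\"onwall's lemma give $Y=0$ up to $\tau$. Let $K$ run through a countable exhaustion of $O$.
\end{proof}

\subsection{Uniform bounds}
This is the step in which the condition $\gamma<(\beta+1)/2$ of \cite{salins} is essential.

\begin{lemma}\label{lem:uniform}
Let $\mu>0$, and let $u_*,a_0\in\R$ satisfy $f+a_0>0$ on $(-\infty,u_*)$. There is a constant $R_0$ with the following property. Let $O$ be a box with $T+\operatorname{diam}O\le\e^{-20}$, and let $O'$ be the set of its points at distance at least $R_0$ from $\partial O$. There is an event of overwhelming probability, determined by $W$ on $[0,T]\times O$, on which every solution of \eqref{eq:u-a} that is continuous on $[0,T]\times\bar O$ and has $a\ge a_0-\e$ almost surely satisfies:
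\begin{enumerate}
\item[(a)] $u\ge u_*-\mu$ on $[R_0,T]\times O'$;
\item[(b)] if $u(0)\ge u_*-\mu$ on $O$, then $u\ge u_*-2\mu$ on $[0,T]\times O'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose coordinates in which $O=\prod_i(-l_i,l_i)$, and put $\alpha=1/(\beta-1)$. For $k\ge0$ let
\[
d_k=A'\sum_{j\ge k}2^{-j(\beta-1)/2},\qquad D_k=[d_k,T]\times\{|x_i|\le l_i-d_k\text{ for all }i\},\qquad R_0=d_0 .
\]
In the interior of $D_{k+1}$ define
\[
\Lambda_k=A(t-d_{k+1})^{-\alpha}+A\sum_{i,\pm}(l_i-d_{k+1}\pm x_i)^{-2\alpha}.
\]
Then $(\Delta-\partial_t)\Lambda_k\le CA^{1-\beta}\Lambda_k^\beta$. Given $A$, we choose $A'$ so large that $\Lambda_k\le\mu2^{k-2}$ on $D_k$ for all $k$.

Let $\sigma_k$ equal $\sigma$ on $[u_*-\mu2^{k+1},u_*]$ and be constant on each side of this interval. Define $r_k$ and $v_k$ by $r_k(0)=0$ and
\[
dr_k=(\Delta r_k-2^{k(\beta-1)}r_k)\,dt+\e\mathbf 1_{D_{k+1}}\sigma_k(v_k)\,dW,\qquad v_k=u_*-\mu2^{k-1}-\Lambda_k+r_k .
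\]
Since $|\sigma_k|\le C2^{k\gamma}$, \eqref{eq:BDG} gives $2^{-k}r_k=\O(\eta_k)$ with $\eta_k=\e2^{-k((\beta+1)/2-\gamma)}$. We apply Lemma \ref{lem:sup} with $\eta=\eta_k$ and sum over $k$. With overwhelming probability, $|r_k|\le\e^{1/2}2^k\le\mu2^{k-2}$ on $[0,T]\times O$ for all $k$. We work on this event.

The hypotheses give $f(u_*-w)+a_0\ge c_\mu w^\beta$ for $w\ge\mu/4$. Hence $f(v_k)+a_0\ge c_\mu'(2^{k\beta}+\Lambda_k^\beta)$. The drift of $v_k$ is
\[
b=(\Delta-\partial_t)\Lambda_k-2^{k(\beta-1)}r_k\le CA^{1-\beta}\Lambda_k^\beta+\e^{1/2}2^{k\beta}.
\]
This is at most $f(v_k)+a$ when $A$ is large and $\e$ is small.

Suppose that $u\ge u_*-\mu2^{k+1}$ on $D_{k+1}$. Then $\sigma_k(v_k)=\sigma(v_k)$ wherever $v_k>u$. Also $v_k\to-\infty$ at the parabolic boundary of $D_{k+1}$. Lemma \ref{lem:comparison}, started from a rational time just after $d_{k+1}$, gives $u\ge v_k\ge u_*-\mu2^k$ on $D_k$. By continuity of $u$, the supposition holds for large $k$. Downward induction to $k=0$ proves (a).

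For (b), start all the cylinders at time $0$ and omit the first term of $\Lambda_k$. Then $v_k(0)\le u(0)$ for $k\ge1$, and the induction runs down to $k=1$.
\end{proof}

\subsection{An approximate front}
Let $\bar f,\bar\sigma\in C_b^\infty(\R)$ agree with $f,\sigma$ on $[-3,3]$. In this subsection the noise is defined for all real times.

\begin{proposition}\label{prop:front}
Let $e$ be a unit vector, and let $s(t)$ be a deterministic function with $|s'|+|s''|\le C$. Put $\zeta=x\cdot e+s(t)$. There are a number $c_\e=2(h-H(e))/I+O(\e)$ and an adapted field $V$, smooth in $x$, such that for $t\ge0$
\[
dV=\big[\Delta V+\bar f(V)+\e^2h+(s'-\e^2c_\e)U'(\zeta)+\mathcal R\big]dt+\e\bar\sigma(V)\,dW+G\,d\xi ,
\]
\[
V-U(\zeta)=\O(\e^{3/5}),\qquad \mathcal R=\O\big(\e^{11/5}+\e^{3/5}|s'(t)|\big),\qquad G=\O(\e^{11/5}).
\]
The fields $V$ and $\mathcal R$ are regular. The estimates are uniform in $e$ and in bounded $h$.
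\end{proposition}

\begin{proof}
We first work in the moving coordinates $(\zeta,y)$, where $y\in\R^{d-1}$ parametrizes $e^\perp$. The noise has the same law in these coordinates, because it is white in time and stationary in space. The operators $L,\Pi,Q$ act in $\zeta$. Put
\[
\lambda=\e^{8/5},\qquad \Theta=\lambda^{-1/4}=\e^{-2/5},\qquad M=\Pi(\sigma(U)W),\qquad m_0=d\langle M\rangle/dt .
\]
Let $\phi_1(t,y)$ and $\psi_1(t,\zeta,y)$ be the stationary Gaussian solutions of
\begin{equation}\label{eq:first}
d\phi_1=(\Delta_y-\lambda)\phi_1\,dt+dM,\qquad d\psi_1=(L+\Delta_y)\psi_1\,dt+Q(\sigma(U)\,dW).
\end{equation}
The term $-\lambda\phi_1$ is the restoring force. Define the second-order sources
\begin{align*}
F&=f''(U)\big(U'\phi_1\psi_1+\tfrac12\psi_1^2\big)+U''\big(|\nabla\phi_1|^2-\tfrac12m_0\big)+h-c_\e U',\\
N\,d\xi&=\sigma'(U)(U'\phi_1+\psi_1)\,dW-U''\phi_1\,dM,
\end{align*}
where $c_\e$ is chosen so that $\E\,\Pi F=0$. Let $\phi_2,\psi_2$ vanish at time $0$ and solve
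\begin{equation}\label{eq:second}
d\phi_2=(\Delta_y-\lambda)\phi_2\,dt+\Pi(F\,dt+N\,d\xi),\qquad d\psi_2=(L+\Delta_y)\psi_2\,dt+Q(F\,dt+N\,d\xi).
\end{equation}
In the appendix we prove the formula for $c_\e$ and the bounds
\begin{equation}\label{eq:moments}
\psi_1,\ \nabla\phi_1=\O(1),\qquad \phi_1,\ F,\ N,\ \psi_2=\O(\Theta),\qquad \phi_2=\O(\Theta^2).
\end{equation}
They hold also for all spatial derivatives, and all these fields are regular. Set
\[
\Phi=\e\phi_1+\e^2\phi_2=\O(\e\Theta),\qquad \Psi=\e\psi_1+\e^2\psi_2=\O(\e),\qquad V=U_\Phi+\Psi,
\]
where the subscript $\Phi$ means evaluation at $\zeta+\Phi$. Note that $\e\Theta=\e^{3/5}$, $\e\Theta^2\le1$ and $\e^3\Theta^2=\lambda\e\Theta=\e^{11/5}$.

By It\^o's formula and $U''=-f(U)$, the drift of $dV-\Delta V\,dt$ is
\[
f(U_\Phi)+f'(U)\Psi+\e^2F+\e^2(U'_\Phi-U')\Pi F-\lambda\Phi U'_\Phi+U''_\Phi\Big(\frac12\frac{d\langle\Phi\rangle}{dt}-|\nabla\Phi|^2\Big).
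\]
The fourth and fifth terms are $\O(\e^{11/5})$. The last term equals $\e^2U''(\frac12m_0-|\nabla\phi_1|^2)+\O(\e^3\Theta^2)$. Taylor's formula and \eqref{eq:moments} give
\[
\bar f(V)=f(U_\Phi)+f'(U)\Psi+\e^2f''(U)\big(U'\phi_1\psi_1+\tfrac12\psi_1^2\big)+\O(\e^3\Theta^2).
\]
By the definition of $F$, the drift is therefore $\bar f(V)+\e^2h-\e^2c_\e U'+\O(\e^{11/5})$.

The noise term of $V$ is
\[
\e\sigma(U)\,dW+\e^2N\,d\xi+(U'_\Phi-U')\big(\e\,dM+\e^2\Pi N\,d\xi\big).
\]
Here $U'_\Phi-U'=\e U''\phi_1+\O(\e^2\Theta^2)$, so the terms containing $U''\phi_1\,dM$ cancel. Also
\[
\bar\sigma(V)=\sigma(U)+\e\sigma'(U)(U'\phi_1+\psi_1)+\O(\e^2\Theta^2).
\]
Hence the noise term is $\e\bar\sigma(V)\,dW+G\,d\xi$ with $G=\O(\e^3\Theta^2)$.

Returning to fixed coordinates adds $s'\partial_\zeta V=s'(U'+\O(\e^{3/5}))$ to the drift. Finally, $V$ and $\mathcal R$ are regular, being smooth functions, with polynomially bounded derivatives, of finitely many regular fields.
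\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{S:proof}

Decreasing $\nu$ if necessary, fix $\mu\in(0,\delta/10)$ such that $f'\le-2\nu$ within distance $12\mu$ of $\pm1$. We call a function \emph{plus} on a set if it is at least $1-\mu$ there, and \emph{tame} if it is at least $-1-\mu$. Given $c>0$ and a unit vector $e$, write $z=x\cdot e$, take orthonormal coordinates $y$ on $e^\perp$, and put
\[
\ell=\e^{-1},\qquad R=\e^{-4},\qquad T=\frac{4\ell}{c\e^2},\qquad B(a,b)=\{|z|\le a\ell,\ |y|_\infty\le bR\}.
\]

\subsection{A slab of the plus phase expands}

\begin{proposition}\label{prop:block}
Suppose that $h-H(e)\ge cI$. There is an event $\mathcal G$ of overwhelming probability, determined by $\xi$ on $[0,T]\times B(10,4)$ and by an independent auxiliary noise, on which every continuous solution of \eqref{eq:SRDE} almost surely satisfies:
\begin{enumerate}
\item[(a)] $u(T)$ is tame on $B(9,1)$;
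\item[(b)] if $u(0)$ is plus on $B(1,2)$ and tame on $B(7,3)$, then $u(T)$ is plus on $B(3,1)$, and $u\ge1-4\mu$ on $[0,T]\times B(\frac18,1)$.
\end{enumerate}
The probability estimate is uniform in $e$ and in bounded $h$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:uniform} with $u_*=-1$ and $a_0=0$, and include its events in $\mathcal G$. This gives (a). Under the hypothesis of (b), it also gives
\begin{equation}\label{eq:floor}
u\ge-1-2\mu\qquad\text{on }[0,T]\times B(6,2).
\end{equation}
In the construction below we replace $\xi$ outside $[0,T]\times B(10,4)$ by an independent white noise on $\R\times\R^d$, and we enlarge the filtration accordingly. This changes neither the law of $W$ nor its increments on $[0,T]\times B(6,2)$. It gives $\mathcal G$ the stated measurability.

\emph{Step 1: the subsolution.} Let $L_0=\sup_{[-3,3]}|f'|$, and define $\omega=\omega_1+\omega_2+\Lambda$ by
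\[
\omega_1=\e^{21/10}+3\mu e^{-\nu t},\qquad \omega_2=3\mu\big(e^{-\nu(z+6\ell)}+e^{-\nu(\ell/4-z)}\big),\qquad \Lambda=e^{(L_0+2)t-3R/2}\sum_i\cosh y_i .
\]
Choose $K_1$ such that $K_1U'\ge2(L_0+2)$ wherever $|U|\le1-\mu$. Let $V$ be given by Proposition \ref{prop:front} with
\[
s(0)=\ell/2,\qquad s'(t)=c\e^2-3K_1\mu e^{-\nu t}.
\]
Then $\ell/2-C\le s(t)\le9\ell/2$ on $[0,T]$, and $s(T)\ge9\ell/2-C$. Since $c_\e\ge3c/2$ for small $\e$,
\begin{equation}\label{eq:speed}
\e^2c_\e-s'\ge K_1\omega_1 .
\end{equation}
Define $v=V-\omega+r$, where $r(0)=0$ and
\[
dr=(\Delta r-4r)\,dt+\e\big(\bar\sigma(V-\omega+r)-\bar\sigma(V)\big)dW-G\,d\xi .
\]
The noise term of $v$ is then exactly $\e\bar\sigma(v)\,dW$.

The noise coefficient of $r$ has $L^m$ norm at most $C_m(\e^{1/10}\omega+\e\|r\|_m)$. We have $\omega(t',x')\le e^{t-t'+|x-x'|}\omega(t,x)$ for $t'\le t$, and $\int p_t(x)e^{|x|}dx\le Ce^{2t}$. So \eqref{eq:BDG} gives
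\[
\sup\frac{\|r\|_m}{\omega}\le C_m\Big(\e^{1/10}+\e\sup\frac{\|r\|_m}{\omega}\Big).
\]
The supremum is finite because $\bar\sigma$ is bounded and $\omega\ge\e^{21/10}$. Thus $r/\omega=\O(\e^{1/10})$. Proposition \ref{prop:front} also gives $\mathcal R/\omega=\O(\e^{1/10})$. By Lemma \ref{lem:sup}, with overwhelming probability,
\begin{equation}\label{eq:good}
|V-U(\zeta)|\le\e^{1/2},\qquad |r|+|\mathcal R|\le\e^{1/20}\omega\qquad\text{on }[0,T]\times B(6,2).
\end{equation}
We include this event in $\mathcal G$.

\emph{Step 2: the differential inequality.} Let $O=\{-6\ell<z<\ell/4,\ |y|_\infty<2R\}$. On $O$, the function $\omega_0=\omega_1+\omega_2$ is at most $7\mu$, and
\[
(\Delta-\partial_t)\omega\le\nu\omega_0-(L_0+1)\Lambda .
\]
At a point where $v>u$, \eqref{eq:floor} and \eqref{eq:good} give $|v|\le2$. Hence $\bar\sigma(v)=\sigma(v)$ and $f(v)\ge f(V-\omega_0)-L_0(\Lambda+|r|)$ there. The drift of $v$ is
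\[
b=f(V)+\e^2h+(s'-\e^2c_\e)U'(\zeta)+\mathcal R+(\Delta-\partial_t)\omega-4r .
\]
By \eqref{eq:speed} and \eqref{eq:good}, for small $\e$,
\begin{equation}\label{eq:key}
b-f(v)-\e^2h\le f(V)-f(V-\omega_0)+2\nu\omega_0-K_1\omega_1U'(\zeta).
\end{equation}
If $|U(\zeta)|>1-\mu$, then $f'\le-2\nu$ on $[V-\omega_0,V]$, and the right side is nonpositive. Otherwise $\zeta$ is bounded. Then $z$ is at distance at least $\ell/2$ from both ends of $O$, and so $\omega_2\le\omega_1$. The right side of \eqref{eq:key} is then at most $(2(L_0+2)-K_1U')\omega_1\le0$.

\emph{Step 3: the boundary.} By \eqref{eq:good}, $v=U(\zeta)-(1+o(1))\omega+o(1)$ uniformly. At time $0$ we have $\omega\ge3\mu$. Thus $v<1-\mu\le u$ where $z\ge-\ell$, and $v<-1-2\mu\le u$ where $z<-\ell$. On the face $z=-6\ell$ we have $\zeta\le-\ell$ and $\omega\ge3\mu$, so again $v<u$. Wherever $\Lambda>4$ we have $v<-2<u$. This covers the faces $|y_i|=2R$.

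It remains to treat the face $z=\ell/4$. Since $H(-e)=H(e)$, we can repeat the construction with $-e$ in place of $e$. This gives a second subsolution $\tilde v$ on the reflected box $\tilde O=\{-\ell/4<z<6\ell,\ |y|_\infty<2R\}$, and we add its event to $\mathcal G$. At points of the face $z=\ell/4$ where $\Lambda\le4$,
\[
v=1-\omega_1-\Lambda-3\mu+o(1),\qquad \tilde v=1-\omega_1-\Lambda+o(1).
\]
So on this face, $\tilde v\le u$ implies $v<u$. In the same way, on the face $z=-\ell/4$, $v\le u$ implies $\tilde v<u$.

Suppose there is a first time $t_*\le T$ at which $v\ge u$ somewhere on the first face or $\tilde v\ge u$ somewhere on the second. Then $t_*>0$. Lemma \ref{lem:comparison} and continuity give $v\le u$ on $O$ and $\tilde v\le u$ on $\tilde O$ up to and including time $t_*$. The previous paragraph then gives strict inequalities on both faces at $t_*$, a contradiction. So both comparisons hold on $[0,T]$.

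\emph{Step 4: conclusion.} Since $T\ll R$, we have $\Lambda=o(1)$ for $|y|_\infty\le R$. On $B(\frac18,1)$ this gives $v\ge1-3\mu-o(1)$ at all times. At time $T$ it gives $v\ge1-o(1)$ for $-3\ell\le z\le0$ and $|y|_\infty\le R$. The subsolution $\tilde v$ covers $0\le z\le3\ell$.
\end{proof}

\subsection{Stability of the plus phase}
We use the following case of Toom's theorem \cite{toom}; see also \cite{sst}.

\begin{theorem}[Toom]\label{thm:toom}
Let $A_1,A_2\subset\Z^d$ be finite nonempty sets with disjoint convex hulls. Declare the points of $\Z^d\times\mathbb N$ defective independently with probability $p$. Let $\iota_0\equiv1$. Set $\iota_{n+1}(x)=1$ if $(x,n)$ is not defective and $\iota_n\equiv1$ on $x+A_1$ or on $x+A_2$, and set $\iota_{n+1}(x)=0$ otherwise. Then $\sup_{x,n}\Pro(\iota_n(x)=0)\to0$ as $p\to0$.
\end{theorem}

By \cite{lss}, defects with a fixed finite range of dependence and small probability are dominated by independent defects with small probability. By monotonicity, Theorem \ref{thm:toom} applies to them as well.

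\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Since $h>h_-$, there are $e$ and $c>0$ with $h-H(e)\ge cI$. Let $u_0\equiv1$. For $(i,j)\in\Z\times\Z^{d-1}$, let $x_{ij}$ be the point with coordinates $z=2\ell i$, $y=2Rj$. Call $(i,j)$ \emph{occupied} at time $n$ if $u(nT)$ is plus on $x_{ij}+B(1,1)$ and tame on $x_{ij}+B(7,1)$. All sites are occupied at time $0$.

Let $\mathcal G_{ijn}$ be the event of Proposition \ref{prop:block} translated by $(nT,x_{ij})$, each with its own auxiliary noise. Call $(i,j,n)$ defective if $\mathcal G_{i-1,j,n}$ or $\mathcal G_{i+1,j,n}$ fails. The range of dependence of the defects does not depend on $\e$, and their probability tends to zero.

Suppose that $(i,j')$ is occupied at time $n$ for all $|j'-j|_\infty\le1$, and that $\mathcal G_{ijn}$ holds. By Proposition \ref{prop:block}, both $(i-1,j)$ and $(i+1,j)$ are occupied at time $n+1$. So the occupied sites contain the set $\{\iota_n=1\}$ for
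\[
A_1=\{-1\}\times\{-1,0,1\}^{d-1},\qquad A_2=\{1\}\times\{-1,0,1\}^{d-1}.
\]
These sets have disjoint convex hulls. By Theorem \ref{thm:toom}, with probability $1-o(1)$ uniformly in $n$, all sites $(0,j')$ with $|j'|_\infty\le1$ are occupied at time $n$ and $\mathcal G_{00n}$ holds. On this event, $u\ge1-4\mu$ on the unit ball throughout $[nT,(n+1)T]$.

Lemma \ref{lem:uniform}, applied to $-u$, gives $u(t)\le1+2\mu$ on the unit ball with probability $1-o(1)$, uniformly in $t$. Hence $\Pro(u(t)\in E_+)\ge1-\delta$ for all $t\ge0$ when $\e$ is small. Let $\pi_+$ be a limit point of the time-averaged laws. It is invariant for the dynamics and under translations, and $\pi_+(E_+)\ge1-\delta$ because $E_+$ is closed.
\end{proof}

\subsection{Disappearance of the minus phase}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Since $h>h_+$, one constant $c>0$ satisfies $h-H(e)\ge cI$ for all $e$. Put $\varrho=\e^{-10}$ and $T'=T\lceil\varrho/\ell\rceil$, and write $B_r(x)$ for Euclidean balls. Say that $u(t)$ has a \emph{droplet} at $x$ if it is plus on $B_\varrho(x)$ and tame on $B_{3\varrho}(x)$.

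\emph{Growth.} Suppose that $u(0)$ is plus on $B_r(0)$, where $\varrho\le r\le2\varrho$, and tame on $B_{3\varrho}(0)$. For each $x_0\in\Z^d\cap B_{r-3\ell/2}(0)$, take $e=x_0/|x_0|$, with $e$ arbitrary if $x_0=0$. Since $R^2\ll\varrho\ell$, the box $x_0+B(1,2)$ lies in $B_r(0)$. The boxes $x_0+B(3,1)$ cover $B_{r+\ell}(0)$. So on the intersection of polynomially many events from Proposition \ref{prop:block}, $u(T)$ is plus on $B_{r+\ell}(0)$.

By Lemma \ref{lem:uniform}(a), with overwhelming probability $u$ is tame on $B_{4\varrho}(0)$ during $[R_0,T']$. We can therefore iterate. We obtain a \emph{growth event} of overwhelming probability on which a droplet at $0$ at time $0$ produces droplets at $\pm\varrho e_1$ at time $T'$. Here $e_1$ is the first coordinate vector. This event is determined by $\xi$ on $[0,T']\times B_{C\varrho}(0)$ and by auxiliary noises.

\emph{Nucleation.} Let $\mathbf n$ be a multi-index of least order with $\int x^{\mathbf n}q\,dx\neq0$. It exists because $q\ne0$ has compact support. Then $q*x^{\mathbf n}$ is a nonzero constant. So a deterministic, compactly supported Girsanov shift of $\xi$ replaces $\e\,dW$ by $\e\,dW+A\,dt$ on $[0,T']\times[-4\varrho,4\varrho]^d$, for any given $A$. Under the new measure, $u$ solves \eqref{eq:u-a} in this cylinder with $a=\e^2h+A\sigma(u)$.

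Choose $A$ so that $a_0=A\inf\sigma$ satisfies $f+a_0>0$ on $(-\infty,1)$, and apply Lemma \ref{lem:uniform}(a) with $u_*=1$. Since the two measures are equivalent, we get a \emph{nucleation event} of some probability $p_\e>0$. It is determined by the noise during $[0,T']$, and on it $u(T')$ has a droplet at $0$ whatever the initial condition.

\emph{Percolation.} Call $(i,k)\in\Z\times\mathbb N$ open if the growth event translated by $(kT',i\varrho e_1)$ holds. Fix $n$, and define backward in time
\[
S_n=\{0\},\qquad S_k=\{i:\ (i,k)\text{ is open, and }i-1\in S_{k+1}\text{ or }i+1\in S_{k+1}\}.
\]
A droplet at $i\varrho e_1$ at time $kT'$, with $i\in S_k$, produces a droplet at $0$ at time $nT'$. Oriented site percolation survives with probability tending to one as its density tends to one \cite{durrett}. Together with \cite{lss}, this gives $\Pro(S_0\ne\emptyset)=1-o(1)$, uniformly in $n$.

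Let $i_k=\min S_k$, with $i_k=0$ if $S_k$ is empty. Let $\mathcal N_k$ be the nucleation event at $i_k\varrho e_1$ during $[(k-1)T',kT']$. Both $i_k$ and the events $\mathcal N_{k+1},\dots,\mathcal N_n$ are determined by the noises attached to later time intervals. Conditionally on those noises, $\mathcal N_k$ has probability $p_\e$. So none of $\mathcal N_1,\dots,\mathcal N_n$ occurs with probability exactly $(1-p_\e)^n$.

Combining this with the upper bound from Lemma \ref{lem:uniform}(a), applied to $-u$, we get for small $\e$
\[
\Pro(u(nT')\in E_+)\ge1-\delta-(1-p_\e)^n
\]
for all bounded continuous initial data. By the Feller property and since $E_+$ is closed, this extends to all $u_0\in\X$. Integrate against an invariant measure and let $n\to\infty$.
\end{proof}

\section{The coexistence interval and comparison with equilibrium}\label{S:comparison}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
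Let $L_\theta=L+2i\theta\partial_z$ and
\[
\tilde J(t,\theta)=e^{2\theta^2t}J(t,\theta)=\int\chi\,|e^{tL_\theta}\psi|^2dz .
\]
We first show that $D(t)=\tilde J(t,1)-\tilde J(t,0)$ is not identically zero. Taylor expansion at $t=0$ gives
\[
D(t)=4t^2\int\chi\,\big((\psi')^2-\psi\psi''\big)dz+O(t^3),
\]
which settles the first case of \eqref{eq:criterion}.

In the second case put $g=f'(U)$, so that $\chi=g'$. For small $t$, the function $Y=\log(e^{tL_\theta}1)$ solves $\partial_tY=Y''+(Y')^2+2i\theta Y'+g$ with $Y(0)=0$. Hence $\operatorname{Re}Y=tg+O(t^2)$, and the part of $\operatorname{Re}Y$ that depends on $\theta$ is $-\frac23\theta^2t^3g''-\frac12\theta^2t^4g''''+O(t^5)$. Therefore
\[
D(t)=-\int g'\Big(\frac43t^3g''(1+2tg)+t^4g''''\Big)dz+O(t^5)=\frac43t^4\int\chi^3dz+O(t^5).
\]

For $r>1$ we have
\[
\Gamma(1,r^2-1)-\Gamma(0,r^2)=-\frac14\int_0^\infty e^{-2r^2t}D(t)\,dt .
\]
By uniqueness of the Laplace transform, this is nonzero for some $r$. Choose $k_0$ with $|k_0|=r$, and unit vectors $e,e'$ with $k_0\cdot e=1$ and $k_0\cdot e'=0$.

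The map $q\mapsto H(e)-H(e')$ is a bounded quadratic form on $L^2$. For a nonzero $\varphi\in C_c^\infty$, take $q(x)=n^{-d/2}\varphi(x/n)\cos(k_0\cdot x)$. As $n\to\infty$, $|\hat q|^2$ concentrates at $\pm k_0$, so the form is nonzero for large $n$. The set on which a nonzero continuous quadratic form does not vanish is open and dense. The set where $h_-<h_+$ contains it, and is open because $h_\pm$ are continuous in $q$.
\end{proof}

For $f(u)=u-u^3$ we have $(U')^2=\frac12(1-U^2)^2$. If $\sigma(u)=a+bu$ on $[-1,1]$, the first integral in \eqref{eq:criterion} equals
\[
-6\int_{-1}^1u\Big(\frac{b^2}2(1-u^2)^2+b(a+bu)(u-u^3)\Big)du=-\frac85ab .
\]
This covers the example in the introduction, where $\sigma$ may grow like $|u|^\gamma$ for any $\gamma<2$. For additive noise, take $P(u)=\frac14(1-u^2)^2(1+au)$ on $[-1,1]$. Then $\int\chi^3dz=-2\int_{-1}^1(P''')^3P\,du=-\frac{768}{35}a+O(a^3)$, which is nonzero for small $a\ne0$.

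In an equilibrium system the pressure is a convex function of the field. Translation-invariant Gibbs states with different magnetizations can therefore coexist for at most countably many values of the field. Theorem \ref{thm:main} and Proposition \ref{prop:generic} show that this rule fails for scalar SRDEs in every dimension $d\ge2$.

Two questions remain open. First, Theorem \ref{thm:main}(ii) shows that all invariant measures lie in the same phase, but we do not prove that there is only one. Second, $H$ is constant if $q$ is radial, and $H\equiv0$ if $f$ is odd and $\sigma$ is even. In these cases the theorem locates the change of phase, but it does not decide whether two phases coexist at the transition.

\appendix
\section{Moment bounds for the correctors}

We prove the claims made after \eqref{eq:second}. By duality, \eqref{eq:gap} holds also for functions with values in a Banach space, such as $L^m(\Omega)$. Moreover $e^{t(L+\Delta_y)}=e^{tL}e^{t\Delta_y}$.

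\emph{All fields except $\phi_2$.} The BDG inequality and \eqref{eq:gap} show that $\psi_1$ and its spatial derivatives are $\O(1)$. The spatial covariance of $M$ is smooth and compactly supported. By Plancherel's theorem, for a multi-index $\mathbf n$,
\[
\E|\partial^{\mathbf n}\phi_1|^2\le C\int_0^\infty e^{-2\lambda t}(1+t)^{-(d-1)/2-|\mathbf n|}dt .
\]
Since $d\ge2$, this is at most $C\Theta^2$ for $\mathbf n=0$ and at most $C$ otherwise. Given the bound on $c_\e$ below, $F$, $N$ and their derivatives are $\O(\Theta)$. By \eqref{eq:gap}, so are $\psi_2$ and its derivatives.

\emph{The constant $c_\e$.} Let $u_1=U'\phi_1+\psi_1$. We use \eqref{eq:cancel}, $\int U'U''=0$ and $\int U'=2$. The condition $\E\,\Pi F=0$ then reads
\[
Ic_\e=2h+\frac12\int\chi\,\E u_1^2\,d\zeta .
\]
By the It\^o isometry and Plancherel's theorem, $-\frac14\int\chi\,\E u_1^2\,d\zeta$ is given by formula \eqref{eq:H}, with $e^{tL}$ replaced by $e^{-\lambda t}U'\Pi+e^{tL}Q$ in the definition of $J$. By \eqref{eq:gap} and \eqref{eq:cancel}, this replacement changes $J$ by at most $C\lambda te^{-\nu t}$. Hence $Ic_\e=2(h-H(e))+O(\lambda)$.

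\emph{The field $\phi_2$.} It is the space-time convolution of $\Pi F\,dt+\Pi N\,d\xi$ with $e^{-\lambda t}p_t(y)$. Time lags $t\le1$ contribute $\O(\Theta)$, also after differentiation, because the derivatives can be placed on the source. For lags $t>1$ we place the derivatives on the kernel. The resulting kernel $g=\mathbf 1_{t>1}e^{-\lambda t}\partial^{\mathbf n}p_t$ satisfies
\begin{equation}\label{eq:kernel}
\iint g^2\,dy\,dt\le C\int_1^\infty e^{-2\lambda t}t^{-1/2}dt\le C\Theta^2 .
\end{equation}
The coefficients $\Pi N(t,y)$ and $\Pi N(t,y')$ are orthogonal in $L^2$ when $|y-y'|$ exceeds the diameter of the support of $q$. Thus
\[
\Big|\int g\,\Pi N\,dy\Big|_{L^2}^2\le C\int g^2|\Pi N|_{L^2}^2\,dy .
\]
By the BDG inequality and \eqref{eq:kernel}, the stochastic integral is $\O(\Theta^2)$.

The field $\Pi F$ is stationary in $(t,y)$, centered, and lies in the second Wiener chaos. Since $\Pi U''=0$, it is a constant plus integrals in $\zeta$ of $\phi_1\psi_1$ and $\psi_1^2$ against integrable weights. We claim that
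\begin{equation}\label{eq:cov}
\iint\big|\operatorname{Cov}\big(\Pi F(t,y),\Pi F(0,0)\big)\big|\,dy\,dt\le C\Theta^2 .
\end{equation}
By symmetry it suffices to consider $t\ge0$. Wick's formula writes the covariance in terms of products of two covariances. In each product one factor is $\operatorname{Cov}(\psi_1(t,\zeta,y),Y)$, where $Y$ is $\phi_1(0,0)$ or $\psi_1(0,\zeta',0)$. The other factor is at most $C\Theta^2$.

Both $\psi_1(t,\zeta,y)$ and $Y$ are stochastic convolutions. At a time $t'<0$, their kernels in the $\zeta$ variable have $L^1$ norms at most $Ce^{-\nu(t-t')}$ and $C$, respectively. Their kernels in $y$ are bounded by heat kernels. The covariance of $W$ is bounded by an integrable function of $y$ alone. Therefore
\[
\int|\operatorname{Cov}(\psi_1(t,\zeta,y),Y)|\,dy\le C\int_{-\infty}^0e^{-\nu(t-t')}dt'\le Ce^{-\nu t},
\]
which proves \eqref{eq:cov}. By Young's inequality, \eqref{eq:kernel} and \eqref{eq:cov}, the convolution of $\mathbf 1_{t>0}\Pi F$ with $g$ has variance at most $C\Theta^4$. All moments are equivalent on the second chaos, so this convolution is $\O(\Theta^2)$.

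\emph{Regularity.} We have now bounded all spatial derivatives by powers of $1/\e$. The equations \eqref{eq:first} and \eqref{eq:second} then bound time increments of length $\tau\le1$ by $C_m\e^{-C}\tau^{1/2}$ in $L^m(\Omega)$. So all the fields are regular. \qed

\end{document}
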